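\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\idle}{\mathsf{idle}}
\newcommand{\pre}{\mathsf{pre}}
\newcommand{\post}{\mathsf{post}}
\newcommand{\im}[1]{\overline{#1}}

\title[An infinite finitely presented nilsemigroup]
{A short construction of an infinite finitely presented nilsemigroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short solution of the problem of L.~N.~Shevrin and M.~V.~Sapir on
finitely presented nilsemigroups. The problem was first solved by
I.~A.~Ivanov-Pogodaev and A.~Ya.~Kanel-Belov, whose example satisfies $x^9=0$.
Ours satisfies $x^2=0$. Its generators are states of finite automata, and its
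relations, of lengths two and three, are listed explicitly. A row of these
automata simulates a row of the same automata that is half as long. Both the
identity and the infiniteness of the semigroup follow from this by induction.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns nilsemigroups given by finitely many relations. We prove the
following.

\medskip
\noindent{\bf Theorem.} {\it There is an infinite finitely presented semigroup
with zero that satisfies the identity $x^2=0$, and hence also the identity
$x^9=0$.}
\medskip

The statement about $x^9=0$ is the main theorem of \cite{IK}. The proof below is
self-contained and uses no earlier results. We first recall where the problem
comes from.

\subsection{Burnside-type problems}

A problem of Burnside type asks whether a finitely generated algebraic system
must be finite when the powers of each single element are restricted. For groups,
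negative answers were given by E.~S.~Golod \cite{Golod} and, for bounded
exponent, by P.~S.~Novikov and S.~I.~Adian \cite{NA}. For semigroups the answer
is much older. A.~Thue \cite{Thue} found an infinite square-free word on three
letters, and M.~Morse and G.~A.~Hedlund \cite{MH} used such a word to obtain an
infinite finitely generated semigroup with $x^2=0$. Their semigroup has
infinitely many defining relations.

\subsection{Problems of finite presentation}

Finitely many relations of the form $w=0$ cannot give such an example. If
arbitrarily long words avoid a finite list of subwords, then so do all powers of
some word. The following question was posed in the Sverdlovsk Notebook; see
\cite{IK} for its history.

\medskip
\noindent{\bf Question (L.~N.~Shevrin, M.~V.~Sapir).} {\it Can an infinite
nilsemigroup be defined by finitely many generators and relations?}
\medskip

I.~A.~Ivanov-Pogodaev and A.~Ya.~Kanel-Belov answered it affirmatively in
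\cite{IK}. Their proof was later presented in the series \cite{IK1,IK2,IK3}. In
it, words encode paths on a family of substitution complexes, and the relations
come from a deterministic colouring of the complexes, which is verified by a long
case analysis.

In 2026 OpenAI \cite{OAI} constructed an infinite finitely presented periodic
group and an infinite-dimensional finitely presented nil algebra. That
construction uses a hierarchy of rewriting systems over growing alphabets,
obtained from a fixed point of a program. The nilpotence index in its statements
may depend on the element.

Our proof uses one rewriting system, given by a table of thirteen rows. It needs
no geometry, no universal machine and no recursion theorem.

\section{Chains of automata and self-simulation}\label{s:scheme}

This section explains the construction and its sources. The proofs do not depend
on it.

\subsection{Scheme of the proof}

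There are two kinds of letters, \emph{cells} and \emph{registers}, and they
alternate in every nonzero word. A cell is a state of a finite automaton. It can
exchange a \emph{short} signal with an adjacent register, or a \emph{long} signal
with the next cell. Each such exchange is a defining relation.

Cells carry labels modulo $4$. The relations force these labels to be
consecutive, so the cells fall into pairs, an even cell followed by an odd one.
The register inside a pair stores a cell. The stored cells, together with the
registers between the pairs, form a word of half the length:
\[
\cdots\ \underbrace{q\ [\,c\,]\ r}_{c}\ \ x\ \
\underbrace{q'\ [\,d\,]\ r'}_{d}\ \cdots
\qquad\longmapsto\qquad \cdots\ c\ x\ d\ \cdots .
\]
The cells $q$ and $r$ deliver the signals of $c$ to the left and to the right. A
delivery has three stages: begin the transition of $c$, pass the signal on, and
finish the transition. As a result, the long word is zero exactly when the short
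one is. Passing to longer words, we get infinitely many nonzero elements. Passing
to shorter words, we halve any period, until it contradicts the labels.

\subsection{Why finitely many signals suffice}

A cell must deliver every signal, including the signals used for delivering.
Giving each delivery a signal of its own would enlarge the list forever. We avoid
this with \emph{clocks}. Two neighbours turn their clocks together until both
show the name of the required signal, and then act on that name. Thus one signal
for turning and one for acting serve for any number of names.

The signal $\tau$ turns the clocks of a cell and of the register in its pair,
while $\alpha$ and $\beta$ begin and finish the transition named on them. A short
signal is passed on unchanged. A long signal cannot be, because neighbouring
pairs would mistake it for one of their own. Instead they turn a second pair of
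clocks to its name, using $\theta$, and exchange $\nu$. The remaining signals are
tests: $\zeta$ and $\eta$ compare clocks, and $\pi_0,\dots,\pi_3$ compare labels.

\subsection{Earlier ideas used here}

The problem is restated in terms of a chain of automata in \cite[\S2.1]{IK},
although it is solved there geometrically, by induction on the levels of a
hierarchy. Self-simulation goes back to P.~G\'acs \cite{Gacs}. It was applied to
aperiodic tilings by B.~Durand, A.~Romashchenko and A.~Shen \cite{DRS}.

The closest work in method is \cite{OAI}. It applies self-simulation to
length-preserving relations, performs a simulated relation as a reversible
transaction, and shows that arbitrary nonzero words can be decoded. We follow the
same general plan. Our nested placement of registers is that of a Toeplitz word
\cite{JK}, and the clocks are a form of time-division multiplexing. The
simplification comes from storing a simulated cell whole, in a single letter.
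Then nothing has to be computed, and only signals have to be delivered.

\subsection{Contents of the sections}

Section~\ref{s:def} defines the semigroup. Section~\ref{s:regular} describes its
nonzero words. Section~\ref{s:local} proves that the simulation is exact.
Section~\ref{s:end} deduces the theorem, and Section~\ref{s:further} discusses
related questions.

\section{Formal definition of the semigroup}\label{s:def}

We write $\zero$ for the zero of the semigroup. We define signals, cells,
transitions, registers and moves in this order. Each definition uses only the
preceding ones.

\subsection{Signals and cells}

There are eleven \emph{signals}:
\[
\text{short: }\ \tau,\ \zeta,\ \alpha,\ \beta;\qquad\qquad
\text{long: }\ \theta,\ \eta,\ \nu,\ \pi_0,\ \pi_1,\ \pi_2,\ \pi_3 .
\]
The subscript of $\pi$ is read modulo $4$. Number the signals in any order by the
elements of $\Z/11$, and identify each signal with its number. A \emph{clock} is
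a component of a letter with values in $\Z/11$. Thus every clock shows some
signal.

\begin{definition}
A \emph{cell} is a quadruple $(i,s,u,t)$ consisting of a \emph{label}
$i\in\Z/4$, a \emph{stage} $s\in\{\idle,\pre,\post\}$, an \emph{inner clock} $u$
and an \emph{outer clock} $t$. A cell is \emph{even} or \emph{odd} according to
its label. The \emph{inner side} of an even cell is its right side, and that of
an odd cell is its left side. The other side is the \emph{outer side}.
\end{definition}

\begin{definition}
A \emph{transition} consists of a \emph{source} (a cell), a \emph{side} (left or
right), a signal, and a \emph{target} (a cell or $\zero$). The transitions with
source $(i,s,u,t)$ are given by those rows of Table~\ref{t:trans} whose condition
holds. Components not mentioned in the last column are unchanged. In particular,
a nonzero target has the same label as the source.
\end{definition}

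\begin{table}[hbtp]
\caption{Transitions of the cell $(i,s,u,t)$.}\label{t:trans}
\centering
\begin{tabular}{|c|c|c|l|l|}\hline
row & side & signal & condition & target\\ \hline
T1 & inner & $\tau$   & $s=\idle$ & $u$ becomes $u+1$\\
T2 & inner & $\alpha$ & $s=\idle$ & $s$ becomes $\pre$\\
T3 & inner & $\beta$  & $s=\post$ & $s$ becomes $\idle$\\
T4 & outer & $\theta$ & none & $t$ becomes $t+1$\\
T5 & outer & $u$      & $s=\pre$, $u$ is short & $s$ becomes $\post$\\
T6 & outer & $\nu$    & $s=\pre$, $u$ is long, $t=u$ & $s$ becomes $\post$\\
T7 & right & $\eta$   & $i$ is odd, $t=0$ & the same cell\\
T8 & right & $\pi_i$  & none & the same cell\\ \hline
Z1 & inner & $\tau$   & $s\ne\idle$ & $\zero$\\
Z2 & inner & $\beta$  & $s=\idle$ & $\zero$\\
Z3 & inner & $\zeta$  & $u\ne0$ & $\zero$\\
Z4 & left  & $\eta$   & $i$ is even, $t\ne0$ & $\zero$\\
Z5 & left  & $\pi_j$  & $j\ne i-1$ & $\zero$\\ \hline
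\end{tabular}
\end{table}

\subsection{Registers}

\begin{definition}
A \emph{register} is a triple $[a,y,b]$ consisting of a \emph{left clock} $a$, a
\emph{content} $y$ and a \emph{right clock} $b$. The content is a cell or a
transition. If $y$ is a left transition, we require its signal to be $a$ and call
the register \emph{busy on the left}. If $y$ is a right transition, we require
its signal to be $b$ and call the register \emph{busy on the right}. The
\emph{label} of the register is the label of $y$, or of the source of $y$ when
$y$ is a transition.
\end{definition}

\begin{definition}
The \emph{left moves} of registers are the following. Each has a short signal.
\[
\begin{array}{lll}
\tau:  & [a,y,b]\to[a+1,y,b] & \text{if $[a,y,b]$ is not busy on the left;}\\
\zeta: & [0,y,b]\to[0,y,b];  & \\
\alpha:& [a,c,b]\to[a,e,b]   & \text{if $e$ is a left transition with source $c$ and signal $a$;}\\
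\beta: & [a,e,b]\to[a,c,b]   & \text{if $e$ is a left transition with target $c$ and signal $a$.}
\end{array}
\]
In the last line, $[a,c,b]$ means $\zero$ if $c=\zero$. The \emph{right moves}
are defined symmetrically, using the right clock and right transitions.
\end{definition}

\subsection{Defining relations}

Let $S$ be the semigroup with zero generated by all cells and registers, subject
to the following relations.
\begin{enumerate}
\item[(R0)] The product of two cells, or of two registers, is $\zero$.
\item[(R1)] $q\,x=q'x'$, whenever a right transition $q\to q'$ and a left move
$x\to x'$ have the same short signal.
\item[(R2)] $x\,q=x'q'$, whenever a right move $x\to x'$ and a left transition
$q\to q'$ have the same short signal.
\item[(R3)] $q\,x\,r=q'x\,r'$ for every register $x$, whenever a right transition
$q\to q'$ and a left transition $r\to r'$ have the same long signal.
\end{enumerate}
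Any of $q',x',r'$ may be $\zero$. This presentation is finite. To get an ordinary
finite semigroup presentation, add $\zero$ as a generator, with the relations
$\zero g=g\zero=\zero$ for all generators $g$.

\medskip
\noindent{\bf Number of letters.} There are $4\cdot3\cdot11^2=1452$ cells. A cell
has at most one transition for each side and signal. So there are at most
$1452\,(11^2+22\cdot11)$ registers, and fewer than $6\cdot10^5$ generators in
all.

\subsection{Chains and steps}

A \emph{chain} is a word in which cells and registers alternate and whose first
and last letters are cells. A \emph{step} replaces, inside a chain, one side of a
relation (R1)--(R3) by the other side. It is \emph{forward} if it replaces the
left-hand side, and \emph{backward} otherwise. The result is either a chain of
the same length or a word containing $\zero$. In the second case we call the step
\emph{fatal}.

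Neither side of a relation (R0) occurs in a chain. Hence any derivation starting
from a chain consists of steps until $\zero$ first appears. This gives two facts
that we use throughout:

\smallskip
\noindent{\it A chain equals $\zero$ in $S$ if and only if some sequence of steps
starting from it ends with a fatal step. Nonzero chains of different lengths are
different in $S$.}

\section{Structure of nonzero chains}\label{s:regular}

\begin{definition}
Consider a chain of the form
\[
V=B_1\,x_1\,B_2\,x_2\cdots x_{n-1}\,B_n,\qquad B_k=q_k\,z_k\,r_k,
\]
where the $q_k$ are even cells, the $r_k$ are odd cells, and the $x_k,z_k$ are
registers. We call the $B_k$ \emph{blocks}. The inner sides of $q_k$ and $r_k$
face $z_k$, and their outer sides face away from it. The chain is \emph{regular}
if the following conditions hold.
\begin{enumerate}
\item[(a)] The label of each cell after the first is one more than the label of
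the preceding cell.
\item[(b)] The cell $q_k$ is idle if and only if $z_k$ is not busy on the left.
The cell $r_k$ is idle if and only if $z_k$ is not busy on the right.
\item[(c)] The inner clocks of $q_k$ and $r_k$ equal the left and right clocks of
$z_k$, respectively.
\item[(d)] The outer clocks of $r_k$ and $q_{k+1}$ are equal.
\end{enumerate}
No condition is placed on the registers $x_k$.
\end{definition}

\begin{proposition}[On nonzero chains]\label{p:regular}
Every nonzero chain satisfies {\rm(a)}. If it begins with an even cell and ends
with an odd cell, then it is regular.
\end{proposition}

\begin{proof}
All subwords of a nonzero word are nonzero.

(a) Let $q\,x\,r$ be a subword, and let $i$ be the label of the cell $q$. If the
label of $r$ is not $i+1$, then rows T8 and Z5 with the signal $\pi_i$ give
$q\,x\,r=\zero$.

Now let the first cell be even and the last odd. By (a), the chain splits into
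blocks.

(b) Consider $q_kz_k$; the case of $z_kr_k$ is symmetric. If $q_k$ is not idle
and $z_k$ is not busy on the left, then Z1 and the move $\tau$ give
$q_kz_k=\zero$. If $q_k$ is idle and $z_k$ is busy on the left, then Z2 and the
move $\beta$ give $q_kz_k=\zero$.

(c) Again it suffices to consider $q_kz_k$. If $q_k$ is not idle, then by (b) we
can apply a backward step T2 (in stage $\pre$) or a forward step T3 (in stage
$\post$). This changes no clock. So we may assume that the cell is idle and the
register is not busy on the left. A step T1 now adds $1$ to both clocks. Repeat
it until the clock of the register shows $0$. If the clocks differed, then Z3 and
the move $\zeta$ give $\zero$.

(d) In $r_kx_kq_{k+1}$, a step T4 adds $1$ to both outer clocks. Repeat it until
the clock of the left cell shows $0$. If the clocks differed, then T7 and Z4 give
$\zero$.
\end{proof}

\begin{definition}
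Let $B$ be a block of a regular chain, and let $y$ be the content of its
register. By (b), both cells of $B$ are idle if $y$ is a cell, and exactly one of
them is not idle if $y$ is a transition. The \emph{value} of $B$ is
\[
\im B=
\begin{cases}
y & \text{if both cells are idle,}\\
\text{the source of $y$} & \text{if one cell is in stage $\pre$,}\\
\text{the target of $y$} & \text{if one cell is in stage $\post$.}
\end{cases}
\]
The \emph{image} of the regular chain $V$ is the word
$\im V=\im{B_1}\,x_1\,\im{B_2}\cdots x_{n-1}\,\im{B_n}$.
\end{definition}

The image either contains $\zero$ or is a chain. In the second case it has half
as many cells as $V$, and its letters have the same labels as the registers
$z_1,x_1,z_2,\dots,z_n$ of $V$.

\section{Local transformations of regular chains}\label{s:local}

\begin{proposition}[On the possible steps]\label{p:steps}
Let $V$ be a regular chain whose image does not contain $\zero$. Every step
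applicable to $V$ is of one of two kinds.
\begin{enumerate}
\item It uses one of the rows {\rm T1--T4}. Then it yields a regular chain with
the same image.
\item It uses {\rm T5} or {\rm T6}. Then the transitions stored in the blocks
concerned define a step of $\im V$ in the same direction, the \emph{induced
step}. Either both steps are fatal, or the step of $V$ yields a regular chain
whose image is the result of the induced step.
\end{enumerate}
\end{proposition}

\begin{proof}
The rows Z1--Z5 could only be used in a forward step. Condition (b) excludes Z1
and Z2, since the move $\tau$ needs a register that is not busy on the given side
and the move $\beta$ needs one that is. Condition (c) excludes Z3. The rows T7
and Z4 can only be used together, which (d) excludes. The rows T8 and Z5 can only
be used together, which (a) excludes. It remains to consider T1--T6.

\smallskip
{\bf Rows T1 and T4.} The step changes, by the same amount, two clocks that (c)
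or (d) requires to be equal. Nothing else changes.

\smallskip
{\bf Rows T2 and T3.} The step changes one block and no clock. It passes between
two forms of the block. In one form, both cells are idle and the content is a
cell $c$. In the other, the content is a transition $e$ on the side of the cell
taking part. For T2, this cell is in stage $\pre$ and $e$ has source $c$. For T3,
it is in stage $\post$ and $e$ has target $c$. Both forms satisfy (b) and have
value $c$. A forward step T3 is not fatal, because the target of $e$ is a letter
of $\im V$.

\smallskip
{\bf Row T5.} Suppose the step acts on $r_kx_k$; the case of $x_kq_{k+1}$ is
symmetric. Let $u$ be the inner clock of $r_k$. The step combines a left move
$x\to x'$, with the short signal $u$, and a change of stage from $\pre$ to
$\post$. A backward step reverses both. By (b) and (c), the content of $z_k$ is a
right transition $c\to c'$ with the same signal $u$. The value of $B_k$ is $c$ in
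stage $\pre$ and $c'$ in stage $\post$. So the induced step uses the relation
$c\,x=c'x'$ of type (R1). If $x'=\zero$, both steps are fatal. Otherwise
(a)--(d) are preserved, and the image changes by the induced step.

\smallskip
{\bf Row T6.} The step acts on $r_kx_kq_{k+1}$. It takes both cells from $\pre$
to $\post$, or both back, and preserves (a)--(d). In each of the two cells the
inner clock equals the outer clock. By (d), all four clocks show the same long
signal. By (b) and (c), the contents of $z_k$ and $z_{k+1}$ are a right
transition $c\to c'$ and a left transition $d\to d'$ with this signal. So the
image changes by the relation $c\,x_k\,d=c'x_k\,d'$ of type (R3).
\end{proof}

\begin{proposition}[On simulation]\label{p:sim}
A regular chain $V$ equals $\zero$ in $S$ if and only if $\im V$ does.
\end{proposition}

\begin{proof}
Let $\im V\ne\zero$. By Proposition~\ref{p:steps}, every step turns $V$ into a
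regular chain whose image equals $\im V$ in $S$, and so is again nonzero. Hence
no sequence of steps from $V$ ends with a fatal step, and $V\ne\zero$.

Conversely, let $V\ne\zero$. No block has value $\zero$, since such a block would
admit a fatal step T3. So \emph{the image of a nonzero regular chain is a chain}.

Take any step of $\im V$. It uses one or two transitions, with some signal
$\sigma$. For each of these transitions $e$, prepare the corresponding block of
$V$ as follows.
\begin{enumerate}
\item If a cell of the block is not idle, make it idle by a backward step T2 or a
forward step T3. The content of the register is now the value of the block.
\item Apply steps T1 on the side of $e$ until the two clocks there show $\sigma$.
\item Make $e$ the content. If the given step is forward, the value is the source
of $e$, and we use a forward step T2. If it is backward, the value is the target
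of $e$, and we use a backward step T3.
\end{enumerate}
If $\sigma$ is long, also apply steps T4 between the two blocks until the two
outer clocks show $\sigma$. By Proposition~\ref{p:steps}(1), the chain is still
regular and has the same image.

Now we can apply a step that induces the given one. For short $\sigma$ it is T5,
with the same move of the same register. For long $\sigma$ it is T6. This step is
not fatal, because $V\ne\zero$. By Proposition~\ref{p:steps}(2), the result of
the given step is therefore the image of a nonzero regular chain. In particular,
it does not contain $\zero$, and the argument applies to it again. Hence no
sequence of steps from $\im V$ ends with a fatal step, and $\im V\ne\zero$.
\end{proof}

\section{Reduction of periodic words to zero}\label{s:end}

We say that a chain has \emph{period} $p$ if any two of its letters at distance
$p$ have the same label. Both cells and registers are counted here.

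\begin{proposition}[On periodic chains]\label{p:period}
Let $m\ge1$. A chain with period $2m$ and with $n\ge\max(2,\,2m-1)$ cells equals
$\zero$.
\end{proposition}

\begin{proof}
We use induction on $m$. Suppose the chain is nonzero. Since $n\ge m+1$, it has a
first and an $(m+1)$-st cell. They are at distance $2m$, so their labels are
equal. By Proposition~\ref{p:regular}, these labels differ by $m$ modulo $4$.
Hence $4$ divides $m$.

Delete the first cell if it is odd, and the last cell if it is even, each with
the adjacent register. The remaining chain $V$ is nonzero, and by
Proposition~\ref{p:regular} it is regular. It has at least $2m-3$ cells, and
therefore at least $m-1$ blocks.

By Proposition~\ref{p:sim}, $\im V$ is a nonzero chain with at least $m-1\ge3$
cells. Its labels are those of every second letter of $V$, so it has period $m$.
This contradicts the induction hypothesis for $m/2$.
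\end{proof}

We can now prove the main result.

\begin{theorem}
The finitely presented semigroup $S$ is infinite and satisfies $x^2=\zero$. In
particular, it is a nilsemigroup satisfying $x^9=\zero$.
\end{theorem}

\begin{proof}
A single cell is a nonzero chain, since no step applies to it. Let
$W=c_1x_1c_2\cdots x_{n-1}c_n$ be a nonzero chain. Replace each cell $c_k$ by the
block
\[
(2k,\idle,0,0)\ \ [0,c_k,0]\ \ (2k+1,\idle,0,0).
\]
The result is a regular chain with $2n$ cells and with image $W$. It is nonzero
by Proposition~\ref{p:sim}. So there are nonzero chains of unbounded length, and
$S$ is infinite.

Suppose that $w^2\ne\zero$ for some word $w$. By (R0), cells and registers
alternate in $w^2$. Hence $w$ has even length $2m$, and exactly one end letter of
$w^2$ is a register. Deleting that letter leaves a nonzero chain with $2m$ cells
and period $2m$. This contradicts Proposition~\ref{p:period}.
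\end{proof}

\section{Further questions}\label{s:further}

The last section of \cite{IK} records several questions of L.~N.~Shevrin. One of
them asks for the least $n$ such that some infinite finitely presented semigroup
satisfies $x^n=0$. The theorem shows that the answer is $2$, since the identity
$x=0$ defines the trivial semigroup.

Another asks for the least number of generators, which we have not tried to
minimise. For the identity $x^2=0$ at least three are needed, because every word
of length four on two letters contains a square.

\medskip
\noindent{\bf Question.} {\it Is there an infinite finitely presented semigroup
with three generators that satisfies $x^2=0$?}
\medskip

Our argument concerns words only, and says nothing about their linear
combinations. It would be interesting to know whether a table of similar size can
replace the hierarchy of \cite{OAI} in the construction of a finitely presented
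nil algebra.

\end{document}
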